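\documentclass{llncs}
\usepackage{amsmath,amssymb,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The F\"uredi--Kahn--Seymour Conjecture\\ via Local Search and Iterated Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In hypergraph $b$-matching we choose a maximum-weight collection of edges that uses each vertex $v$ at most $b_v$ times. Parekh and Pritchard showed that the natural linear program can be rounded with a loss of $k-1+\frac1k$, where $k$ is the size of the largest edge. We show that each edge need only pay for its own size: there is a $b$-matching whose weight reaches the LP optimum once every edge $e$ is counted $|e|-1+\frac1{|e|}$ times. For $b=1$ this proves a 1993 conjecture of F\"uredi, Kahn and Seymour. The coefficient is best possible whenever a projective plane of order $|e|-1$ exists. We can attain the bound within a factor $1+\eps$ in time polynomial in the input size and $1/\eps$, with no restriction on edge sizes.

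The passage from matchings to $b$-matchings uses a reduction that respects both capacities and edge sizes. The same reduction gives an LP-relative $(k-1)$-approximation for $k$-hypergraph $b$-matching whenever there is no projective plane of order $k-1$.
\end{abstract}

\section{Introduction}

A \emph{matching} in a hypergraph $H=(V,E)$ is a set of pairwise disjoint edges. Edges are nonempty, and parallel edges are allowed. In the \emph{$b$-matching} problem we are also given weights $w_e\ge0$, integer vertex limits $b_v\ge 0$, and edge capacities $c_e$, which are nonnegative integers or $\infty$. Writing $A$ for the vertex-edge incidence matrix, we look for a good integral point of the relaxation
\[
\LP:=\max\{w\cdot x : Ax\le b,\ 0\le x\le c\}.
\]
Its integral points are the \emph{$b$-matchings}. A \emph{fractional matching} is a vector $x\ge0$ with $Ax\le\mathbf 1$. An \emph{LP-relative $\alpha$-approximation} is a polynomial-time algorithm that returns a $b$-matching of weight at least $\LP/\alpha$. Throughout, let
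\[
g(k):=k-1+\tfrac1k,\qquad g_e:=g(|e|).
\]

A \emph{$k$-hypergraph} is one whose edges have size at most $k$. The main theorem of Parekh and Pritchard~\cite{PP} is an LP-relative $g(k)$-approximation for $k$-hypergraph $b$-matching. In this guarantee a single large edge sets the price for all the others. F\"uredi, Kahn and Seymour~\cite{FKS} conjectured that, for matchings, the price can be set edge by edge: some matching $M$ satisfies $\sum_{e\in M}g_ew_e\ge\LP$.

\subsection{Results}

We prove the conjecture, and we do so for all $b$-matchings.

\begin{theorem}\label{thm:main}
For every hypergraph, and all weights, limits and capacities, there is a $b$-matching $z$ with
\[
\sum_{e\in E}\Big(|e|-1+\frac1{|e|}\Big)\,w_ez_e\ \ge\ \LP .
\]
\end{theorem}

\noindent Since $g$ is increasing, this contains the integrality gap bound of \cite{PP}. If a projective plane of order $k-1$ exists, then with unit weights it has $\LP=g(k)$ and no two disjoint edges. So the coefficient for size $k$ cannot be lowered for any such $k$, whatever coefficients are used for the other sizes.

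The $b$-matching polytope is down-closed, so separation turns Theorem~\ref{thm:main} into a statement about sampling.

\begin{corollary}
For every feasible solution $x$ of the relaxation, there is a random $b$-matching $z$ with $\mathbb E[z_e]\ge x_e/g_e$ for all edges $e$.
\end{corollary}

The proof can be made constructive at an arbitrarily small loss.

\begin{theorem}\label{thm:alg}
Given an instance and $\eps\in(0,1)$, we can find a $b$-matching $z$ with $(1+\eps)\sum_e g_ew_ez_e\ge\LP$ in time polynomial in the input size and $1/\eps$. The degree of the polynomial does not depend on the edge sizes.
\end{theorem}

\noindent The algorithm of \cite{PP} attains its bound $g(k)$ with no $\eps$. We do not know how to remove the $\eps$ from Theorem~\ref{thm:alg}. Theorem~\ref{thm:main} itself is exact.

Parekh and Pritchard also ask for the integrality gap when $k-1$ is not a prime power. We do not determine it, but we show that their ratio can be improved unless a plane exists.

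\begin{theorem}\label{thm:plane}
Let $k\ge3$, and suppose that there is no projective plane of order $k-1$. Then $k$-hypergraph $b$-matching, with any capacities, has an LP-relative $(k-1)$-approximation.
\end{theorem}

\noindent By the Bruck--Ryser theorem~\cite{BR}, this applies to infinitely many $k$, including $7$, $15$ and $22$. For $b=1$ and unit weights the bound is due to F\"uredi~\cite{F81}. Our proof is a short adaptation of the arguments in \cite{F81,CL}.

\subsection{Related Work}

\paragraph{Hypergraph matching.}
F\"uredi, Kahn and Seymour~\cite{FKS} proved their conjecture when the hypergraph is uniform, when it is intersecting, and when the weights are constant. Chan and Lau~\cite{CL} made the uniform case algorithmic. For general hypergraphs, Brubach et al.~\cite{BSSX} obtained the coefficient $|e|+O(|e|\exp(-|e|))$, and Anegg, Angelidakis and Zenklusen~\cite{AAZ} obtained $|e|-(|e|-1)x_e$.

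The closest work we know of is by Bansal and Harris~\cite{BH}. They proved the conjecture when all edges have size at most $3$. In general they obtained the coefficient $|e|-|e|/(|e|^2+|e|-1)$, and slight refinements of it. These save about $1/|e|$ over the greedy coefficient $|e|$, whereas the conjecture asks for a saving of nearly $1$.

\paragraph{Hypergraph $b$-matching.}
The bound $g(k)$ of \cite{PP} is proved by iterated packing, a method introduced in \cite{P11}. The per-edge bound of \cite{AAZ} also holds for $b$-matchings. Cong and Zhao~\cite{CZ} recently extended the bound $g(k)$ to $k$-matchoids, again in terms of the largest size $k$.

It is remarked in \cite{PP} that cloning vertices does not reduce capacitated $b$-matching to matching, because several copies of one edge might be chosen. We show that cloning does work at an extreme point of the LP. The construction is the slot-filling of Shmoys and Tardos~\cite{ST}, with a suitable edge placed first at each vertex.

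\paragraph{Other work.}
Ratios well below $k-1$ are possible if we compare with the integral optimum instead of the natural LP. Berman~\cite{Ber} obtained $\frac{k+1}2+\eps$ for weighted matching by local search on squared weights, and Hajiaghayi and Mittal~\cite{HM} have now reached $(\frac14+o(1))k$. We take from Berman the idea of optimizing a power of the weights and charging each edge to the solution edges that it meets. Our exponent is different, and our weights depend on the fractional solution.

Our analysis balances the mass of a neighborhood against the mass of a clique in it. In this respect it resembles the fractional coloring bound of Molloy and Reed~\cite{MR} and the local versions studied by Kelly and Postle~\cite{KP}. Our clique estimate is in the spirit of the quadratic inequalities for intersecting families in \cite{FKS}.

Section~\ref{sec:overview} sets up the method. Section~\ref{sec:match} proves the conjecture for matchings without regard to running time, and contains the main new arguments. Section~\ref{sec:b} treats $b$-matchings and then gives the polynomial-time algorithm. Theorem~\ref{thm:plane} is proved in Section~\ref{sec:plane}.

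\section{Overview of the Method}\label{sec:overview}

Fix a hypergraph with a fractional matching $x$, and put $y_e:=x_e/g_e$. We write $x(S)$ for $\sum_{e\in S}x_e$, and $t^+$ for $\max\{t,0\}$. Following \cite{PP}, we say that $y$ is a \emph{$\lambda$-convex combination} of matchings if $y=\sum_i\mu_i\chi^{M_i}$, where the $M_i$ are matchings, $\mu_i\ge0$ and $\sum_i\mu_i=\lambda$. The empty matching is allowed. Our goal is to reach $\lambda=1$.

\begin{proposition}[Carr and Vempala~\cite{CV}]\label{prop:cv}
Suppose that for every $w\in\R^E_+$ there is a matching $M$ with $w\cdot y\le\lambda\,w(M)$. Then $y$ is a $\lambda$-convex combination of matchings. If $y$ and $\lambda$ are rational and an oracle supplies $M$ for rational $w$, then such a combination can be computed in time polynomial in the encoding length of $y$ and $\lambda$.
\end{proposition}

Let $N[e]$ be the set of edges that meet $e$, including $e$ itself. Define the \emph{overlap} of $e$ as
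\[
n_e:=\sum_{f\in N[e]}(|e\cap f|-1)\,x_f\ \ge\ (|e|-1)x_e .
\]
Adding up the constraints at the vertices of $e$ gives
\begin{equation}\label{eq:nbhd}
x(N[e])\le|e|-n_e .
\end{equation}

Suppose that $y(N[u])\le1$ for some edge $u$, and that the restriction of $y$ to $E-u$ is a $\lambda$-convex combination with $\lambda\ge1$. The matchings that meet $u$ have total multiplier at most $1-y_u$. So we can add $u$ to matchings of total multiplier exactly $y_u$, splitting one term if necessary. This is a \emph{packing step}~\cite{P11,PP}.

We may therefore delete such edges one at a time, along with the edges having $x_e=0$, and pack them back at the end. We call the remaining instance \emph{reduced}: every edge $u$ has $x_u>0$ and $y(N[u])>1$. All neighborhoods and overlaps are taken in this instance.

\begin{lemma}\label{lem:reduced}
In a reduced instance, every edge $e$ has $|e|\ge2$ and $n_e>0$. If $|e|=2$, then $n_e<\frac12$.
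\end{lemma}
\begin{proof}
An edge $e$ of size $1$ would have $y(N[e])\le x(N[e])\le1$. So all sizes are at least $2$, which gives $n_e>0$ and $y\le\frac23x$. If $|e|=2$, then \eqref{eq:nbhd} gives $1<y(N[e])\le\frac23(2-n_e)$. \qed
\end{proof}

We now give each edge a rate, which is high when the edge is small and has little overlap. Let
\[
\tau_k:=1-\frac1k=k-g(k),\qquad
P_2:=\frac32,\qquad P_3:=\frac74,\qquad P_k:=3-\frac5k+\frac3{k^2}\quad(k\ge4).
\]
The \emph{rate} of $e$ is
\begin{equation}\label{eq:rate}
\rho_e:=1+\theta_e,\qquad\text{where}\qquad \theta_e:=\frac{(P_{|e|}-n_e)^+}{g_e}.
\end{equation}
Finally, let $\beta:=\log_2\frac32$. Thus $2^\beta=\frac32$ and $\frac53\le\frac1\beta\le\frac74$.

Given $w$, we will take a matching $M$ that is locally optimal for the modified weights $\big(w_e/(g_e\rho_e)\big)^{1/\beta}$. Each edge is charged to the edges of $M$ that it meets. The large charges on an edge $u\in M$ come from pairwise intersecting edges, and we control them with a quadratic inequality. To control the small charges we use a weak form of the theorem itself, namely that $y$ is a $\lambda$-convex combination for some $\lambda$. The outcome is that $y$ is also a $\frac{1+\lambda}2$-convex combination, which drives $\lambda$ down to $1$.

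\section{Non-Polynomial Time Algorithm for Hypergraph Matching}\label{sec:match}

Throughout this section the instance is reduced, and $y=\sum_i\mu_i\chi^{M_i}$ is a $\lambda$-convex combination of matchings with $\lambda\ge1$. A family of edges is a \emph{clique} if every two of its members intersect. Every clique $K$ has $y(K)\le\lambda$.

\subsection{Local Search and Charging}

Let $W\in\R_+^E$, and let $M$ be a matching whose edges have positive $W$-weight. Put $T_e:=M\cap N[e]$. For $u\in M$ and $e\in N[u]$, the \emph{gain} of $e$ at $u$ is
\[
\gamma_{eu}:=\frac{\big(W_e-W(T_e-u)\big)^+}{W_u}.
\]
To \emph{insert} a matching $I$ is to replace $M$ by $(M\setminus\bigcup_{e\in I}T_e)\cup I$. We call $M$ \emph{locally optimal} if $W(M)$ cannot be increased by inserting either
\begin{itemize}
\item a matching with at most two edges, or
\item a set $\{e\in M_i\cap N[u]:\gamma_{eu}>0\}$, for some $i$ and some $u\in M$.
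\end{itemize}

Suppose that $M$ is locally optimal. Then $W_e\le W(T_e)$ for every $e$, so all gains lie in $[0,1]$. Inserting a matching $I\subseteq N[u]$ whose edges have positive gain at $u$ increases $W(M)$ by at least $W_u(\sum_{e\in I}\gamma_{eu}-1)$. Consequently, for each $u\in M$,
\begin{align}
\gamma_{eu}+\gamma_{fu}&\le1\quad\text{for all disjoint }e,f\in N[u],\label{eq:pair}\\
\sum_{e\in N[u]}\gamma_{eu}\,y_e&=\sum_i\mu_i\sum_{e\in M_i\cap N[u]}\gamma_{eu}\ \le\ \lambda.\label{eq:avg}
\end{align}

Charges are determined by the increasing function $F:[0,1]\to[\frac12,1]$ given by
\[
F(\gamma):=\begin{cases}1-\frac12(1-\gamma)^\beta&\text{if }\gamma\le\frac12,\\ \gamma^\beta&\text{if }\gamma\ge\frac12.\end{cases}
\]
Both formulas give $F(\frac12)=\frac23$.

\begin{lemma}\label{lem:charge}
If $M$ is locally optimal, then every edge $e$ satisfies $W_e^\beta\le\sum_{u\in T_e}F(\gamma_{eu})\,W_u^\beta$.
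\end{lemma}
\begin{proof}
Let $\Delta:=W(T_e)-W_e\ge0$, so that $\gamma_{eu}=(1-\Delta/W_u)^+$. If $\Delta=0$, all these gains equal $1$, and the claim is the subadditivity of $z^\beta$. Otherwise scale $W$ so that $\Delta=1$. Then $F(\gamma_{eu})W_u^\beta=\psi(W_u)$, where
\[
\psi(z):=\max\big\{\tfrac12z^\beta,\ z^\beta-\tfrac12,\ ((z-1)^+)^\beta\big\}.
\]
Indeed, the three terms attain the maximum on $[0,1]$, $[1,2]$ and $[2,\infty)$ respectively. Since $W_e^\beta=(W(T_e)-1)^\beta\le\psi(W(T_e))$, it suffices to show that $\psi$ is subadditive.

Let $p\ge q>0$. We bound each of the three terms of $\psi(p+q)$ by $\psi(p)+\psi(q)$. For the first term this is immediate. For the others, note that $s\mapsto(t+s^{1/\beta})^\beta$ is convex on $s\ge0$ for each $t\ge0$, being an $\ell_{1/\beta}$ norm. Taking $t=p$ and interpolating between $s=0$ and $s=p^\beta$ gives
\[
(p+q)^\beta\le p^\beta+\tfrac12q^\beta,
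\]
which handles the second term.

If $p<1$, then $p+q<2$ and the third term is at most the second. If $p\ge1\ge q$, take $t=p-1$ and interpolate between $s=0$ and $s=1$ to get
\[
(p-1+q)^\beta-\tfrac12q^\beta\le\max\{(p-1)^\beta,\ p^\beta-\tfrac12\}\le\psi(p).
\]
If $q\ge1$, concavity of $z^\beta$ gives $(p-1+q)^\beta\le(p^\beta-\frac12)+(q^\beta-\frac12)$. \qed
\end{proof}

\subsection{Cliques with a Small Cover}

For $k\ge2$, put $\nu_k:=\tau_k/g(k)$, so that $1/\nu_k=k+\frac1{k-1}$. Define
\[
h_k(n):=\begin{cases}1-n/g(k)&\text{if }0\le n\le\frac1k,\\ \nu_k/n&\text{if }n\ge\frac1k.\end{cases}
\]
The two formulas agree at $n=\frac1k$. Also $h_k(n)\le\nu_k/n$ for all $n>0$, because $n(1-n/g(k))$ is increasing on $[0,\frac1k]$.

\begin{lemma}\label{lem:clique}
Let $K$ be a clique whose members all meet a set $U$ of $k\ge2$ vertices. Then $\sum_{e\in K}x_e\,h_k(n_e)\le1$.
\end{lemma}
\begin{proof}
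Put $d_e:=x_e/n_e$. For any $q\in\R^K$, we have $2q_eq_f\le q_e^2x_f/x_e+q_f^2x_e/x_f$, and so
\begin{equation}\label{eq:quad}
\sum_{v\in V}\Big(\sum_{e\in K:\,v\in e}q_e\Big)^2
=q(K)^2+\sum_{e,f\in K}(|e\cap f|-1)q_eq_f
\le q(K)^2+\sum_{e\in K}\frac{q_e^2}{d_e}.
\end{equation}
Let $K_a$ be the set of members of $K$ that contain $a$. For distinct $a,a'\in U$, write
\[
D_0:=d\Big(\bigcap_{v\in U}K_v\Big),\quad D_a:=d(K_a),\quad \bar D_a:=d(K\setminus K_a),\quad D_{aa'}:=d(K_a\setminus K_{a'}).
\]
We claim that
\begin{equation}\label{eq:three}
D_0\le\tfrac1{k-1},\qquad D_{aa'}D_{a'a}\le1,\qquad (D_a-1)\bar D_a\le1 .
\end{equation}
Each of these follows from \eqref{eq:quad}, with $q$ equal to zero where it is not specified.
\begin{itemize}
\item Take $q=d$ on the edges containing $U$. This gives $kD_0^2\le D_0^2+D_0$.
\item Take $q=d$ on $K_a\setminus K_{a'}$ and $q=-td$ on $K_{a'}\setminus K_a$. Keeping only $a$ and $a'$ on the left gives $2tD_{aa'}D_{a'a}\le D_{aa'}+t^2D_{a'a}$. Now set $t=D_{aa'}$.
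\item Take $q=d$ on $K_a$ and $q=-td$ on $K\setminus K_a$. Keeping only $a$ on the left gives $2tD_a\bar D_a\le D_a+t^2\bar D_a(1+\bar D_a)$. Now set $t=D_a/(1+\bar D_a)$.
\end{itemize}

Choose $a\in U$ to maximize $D_a$. There are three cases. In the first two we show that $d(K)\le1/\nu_k$, which suffices because $h_k(n)\le\nu_k/n$.

\emph{Case (I): $D_a\le\frac k{k-1}$.} Let $\delta:=\frac1{k-1}-D_0\ge0$. For distinct $v,v'\in U$ we have $D_{vv'}\le D_a-D_0\le1+\delta$. Together with $D_{vv'}D_{v'v}\le1$, this gives $D_{vv'}+D_{v'v}\le2+\delta^2$. An edge that meets $U$ without containing it separates at least $k-1$ unordered pairs of $U$. Summing over the pairs, we get $(k-1)(d(K)-D_0)\le\binom k2(2+\delta^2)$. As $k\delta/2\le1$, it follows that $d(K)\le D_0+k+\delta=1/\nu_k$.

\emph{Case (II): $\frac k{k-1}<D_a\le k$.} By \eqref{eq:three}, $d(K)\le D_a+1/(D_a-1)$. This expression is convex in $D_a$, and equals $1/\nu_k$ at both ends of the interval.

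\emph{Case (III): $D_a>k$.} Put $r:=1/D_a<\frac1k$. For all $n>0$,
\[
h_k(n)\le1-\frac{2r}{g(k)}+\frac{r^2}{g(k)\,n}.
\]
For $n\le\frac1k$ this is the AM--GM inequality. It extends to $n\ge\frac1k$ because $n$ times the left side is then constant, while $n$ times the right side increases. Since $x(K_a)\le1$, the edges of $K_a$ contribute at most $1-2r/g(k)+r^2D_a/g(k)=1-r/g(k)$. By \eqref{eq:three}, the remaining edges contribute at most
\[
\nu_k\bar D_a\le\frac{\nu_kr}{1-r}\le\frac{\nu_kr}{\tau_k}=\frac r{g(k)} .
\]
The two contributions add up to at most $1$. \qed
\end{proof}

To apply this lemma we compare the rates with the functions $h_k$. For $k\ge3$ let $B_k:=P_k-2\tau_k$. Thus
\[
B_3=\tfrac5{12},\qquad B_k=1-\frac{3\tau_k}k\quad(k\ge4),
\]
and $B_3<B_4=\frac7{16}<B_5<\dots<1$.

\begin{lemma}\label{lem:rates}
Let $e$ be an edge of size $j$.
\begin{enumerate}
\item[(a)] We have $\theta_e\le h_2(n_e)\le1$. If $j\ge3$, then also $P_j^2\le\frac43g(j)$.
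\item[(b)] If $3\le i\le j$, then $(P_j-B_i-n_e)^+/g(j)\le\tau_i\,h_i(n_e)$.
\item[(c)] If $j\ge3$, then $(P_j-B_3-n_e)^+/g(j)\le\frac34\,h_2(n_e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $j=2$, then $n_e<\frac12$ by Lemma~\ref{lem:reduced}, so $\theta_e=1-\frac23n_e=h_2(n_e)$. Now let $j\ge3$. We have
\[
P_{j+1}-P_j\le\frac{\tau_j}j,\qquad
\frac{g(j+1)}{g(j)}=1+\frac{j^2+j-1}{j^3+1}\ge\Big(1+\frac1{2j}\Big)^2 .
\]
For $j=3,4,5$ the first inequality reads $\frac3{16}\le\frac29$, $\frac{73}{400}\le\frac3{16}$ and $\frac{13}{100}\le\frac4{25}$. For $j\ge6$ it follows from $\frac5{j(j+1)}\le\frac{j-1}{j^2}$. The second inequality is equivalent to $3j^3\ge4j^2+4j+1$.

Let $3\le i\le j$ and $0\le B\le B_i$. Then $P_j-B\ge2\tau_j$, so $P_{j+1}-B\le(1+\frac1{2j})(P_j-B)$. Hence both $(P_j-B)^2/g(j)$ and $(P_j-B)/g(j)$ are nonincreasing in $j$, for $j\ge i$.

Next, for $Q\ge0$ and $C>0$, the inequality $(Q-n)^+/g(j)\le C\,h_\ell(n)$ holds for all $n\ge0$ provided that
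\[
Q/g(j)\le C\qquad\text{and}\qquad Q^2/g(j)\le4C\nu_\ell .
\]
Indeed, for $n\ge1/\ell$ we use $n(Q-n)\le Q^2/4$. On $[0,1/\ell]$ the function $h_\ell$ is linear, so it is enough to compare at the endpoints.

By monotonicity, we need only check these two conditions at the smallest allowed $j$. For (a) they read $\frac34\le1$ and $\frac{21}{16}\le\frac43$. For (b) they read $2\tau_i/g(i)\le\tau_i$ and $4\tau_i^2/g(i)\le4\tau_i\nu_i$. For (c) they read $\frac47\le\frac34$ and $\frac{16}{21}\le1$. \qed
\end{proof}

\subsection{The Total Charge on an Edge}

\begin{lemma}\label{lem:load}
If $M$ is locally optimal and $u\in M$, then
\[
\sum_{e\in N[u]}x_e\rho_eF(\gamma_{eu})\le\frac{1+\lambda}2\,g_u\rho_u .
\]
\end{lemma}
\begin{proof}
Write $k:=|u|$, $\gamma_e:=\gamma_{eu}$ and $F_e:=F(\gamma_e)$, and let
\[
R:=\sum_{e\in N[u]}x_e(\rho_eF_e-1).
\]
We will prove that
\begin{equation}\label{eq:R}
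R\le1\quad\text{if }k=2,\qquad\qquad R\le B_k\lambda+\tau_k\quad\text{if }k\ge3 .
\end{equation}
This implies the lemma. By \eqref{eq:nbhd}, the sum in the statement is at most $k-n_u+R$. For $k=2$ this is at most $3-n_u=g_u\rho_u$. For $k\ge3$ it is at most
\[
g(k)+P_k-n_u+B_k(\lambda-1)\le g_u\rho_u+\lambda-1,
\]
and $g_u\rho_u\ge2$.

\medskip\noindent\emph{A random clique.}
Choose $a\in u$ uniformly at random. Independently, choose $t\in[0,\frac12]$ with $\Pr[t\le s]=3(1-(1-s)^\beta)$. This is a valid distribution because $2^{-\beta}=\frac23$. Let
\[
K:=\{e\in N[u]:a\in e,\ \gamma_e>t\}\ \cup\ \{e\in N[u]:\gamma_e>1-t\}.
\]
Two members of $K$ either both contain $a$, or have gains adding to more than $1$. So $K$ is a clique by \eqref{eq:pair}, and so is $K\cup\{u\}$. Let $i$ be the smallest size of an edge in $K\cup\{u\}$. Then $2\le i\le k$, and Lemma~\ref{lem:clique}, with $U$ an edge of that size, gives
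\begin{equation}\label{eq:K}
\sum_{e\in K}x_eh_i(n_e)\le1 .
\end{equation}

If $\gamma_e\le\frac12$, then $\Pr[e\in K]\ge\frac1k\Pr[t<\gamma_e]=\frac3k(2F_e-1)$. If $\gamma_e\ge\frac12$, then
\[
\Pr[e\in K]\ge\tfrac1k+\tau_k\Pr[t>1-\gamma_e]=1-3\tau_k(1-F_e).
\]
Let $\langle p,q,r\rangle$ denote the function on $[\frac12,1]$ that takes the values $p,q,r$ at $\frac12,\frac23,1$ and is linear in between. We have shown that
\begin{equation}\label{eq:phi}
\Pr[e\in K]\ge\varphi(F_e),\qquad\text{where }\varphi:=\langle0,\tfrac1k,1\rangle .
\end{equation}
Also, since $\theta_e\le1$,
\begin{equation}\label{eq:lin}
\rho_eF_e-1=\theta_e(2F_e-1)-(1-\theta_e)(1-F_e)\le\theta_e(2F_e-1).
\end{equation}

\medskip\noindent\emph{The case $k\le3$.}
Here $2F_e-1\le\varphi(F_e)$, so \eqref{eq:phi} and \eqref{eq:lin} give $R\le\mathbb E\sum_{e\in K}x_e\theta_e$. When $i=2$, the sum is at most $1$, by \eqref{eq:K} and Lemma~\ref{lem:rates}(a). This settles $k=2$.

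When $i=3$, Lemma~\ref{lem:rates}(b) gives $\theta_e\le B_3/g_e+\tau_3h_3(n_e)$ on $K$. So the sum is at most $B_3\,y(K)+\tau_3\le B_3\lambda+\tau_3$. Since $1\le B_3\lambda+\tau_3$, this settles $k=3$.

\medskip\noindent\emph{The case $k\ge4$.}
Write $B:=B_k$, and define
\[
\eta_e:=\begin{cases}\tau_k\theta_e&\text{if }|e|=2,\\ (P_{|e|}-B-n_e)^+/g_e&\text{if }|e|\ge3.\end{cases}
\]
We always have $\sum_{e\in K}x_e\eta_e\le\tau_k$. If $i=2$, this follows from \eqref{eq:K} and parts (a) and (c) of Lemma~\ref{lem:rates}, since $B\ge B_3$ and $\tau_k\ge\frac34$. If $i\ge3$, it follows from \eqref{eq:K} and part (b), since $B\ge B_i$ and $\tau_k\ge\tau_i$. In view of \eqref{eq:avg} and \eqref{eq:phi}, the bound \eqref{eq:R} will follow once we show that every $e\in N[u]$ satisfies
\begin{equation}\label{eq:point}
\rho_eF_e-1\le\frac{B\gamma_e}{g_e}+\eta_e\,\varphi(F_e).
\end{equation}

Regard $\gamma$ as a function of $F=F(\gamma)$. On $[\frac12,\frac23]$ it equals $1-(2-2F)^{1/\beta}$, which is concave and so lies above its chord. On $[\frac23,1]$ it equals $F^{1/\beta}$, which is convex. Its slope there is $\frac3{4\beta}\ge\frac54$ at the left end, and $\frac1\beta\le\frac74$ at the right end. The tangents at the two ends give
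\begin{equation}\label{eq:tangents}
\gamma_e\ge\langle0,\tfrac12,\tfrac{11}{12}\rangle(F_e)\qquad\text{and}\qquad\gamma_e\ge\langle0,\tfrac5{12},1\rangle(F_e).
\end{equation}

Suppose first that $|e|=2$. By \eqref{eq:lin} and $\theta_e\le1$, it suffices to show that $2F_e-1\le\frac23B\gamma_e+\tau_k\varphi(F_e)$. After substituting the first bound in \eqref{eq:tangents}, we need only check the points $\frac12,\frac23,1$. The conditions there are
\[
0\le0,\qquad \tfrac13\le\tfrac13B+\tfrac{\tau_k}k,\qquad 1\le\tfrac{11}{18}B+\tau_k .
\]
The second holds with equality. The third holds because $\frac{11}{18}\cdot\frac7{16}>\frac14\ge\frac1k$.

Now suppose that $|e|=j\ge3$. Substitute the second bound in \eqref{eq:tangents} into \eqref{eq:point}, and check the same three points. At $\frac12$ we use $\theta_e\le1$, and at $1$ we use $\theta_e\le B/g(j)+\eta_e$. At $\frac23$ we need
\[
2\theta_e-1\le\frac{5B}{4g(j)}+\frac{3\eta_e}k .
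\]
Since $\theta_e\le B/g(j)+\eta_e$ and $\eta_e\le(P_j-B)/g(j)$, it suffices that
\[
\tfrac34B+(2-\tfrac3k)(P_j-B)\le g(j).
\]
As $2-\frac3k\le1+B$, the left side is at most
\[
P_j+B(P_j-\tfrac14)-B^2\le P_j+\tfrac14(P_j-\tfrac14)^2 .
\]
For $j=3$ this equals $\frac{37}{16}<\frac73$. For $j\ge4$ we have $P_j\ge\frac{31}{16}$, and hence $\frac12P_j^2-\frac78P_j-\frac1{64}\ge0$. So the expression is at most $\frac34P_j^2$, which is at most $g(j)$ by Lemma~\ref{lem:rates}(a). This proves \eqref{eq:point}. \qed
\end{proof}

Multiply the inequality of Lemma~\ref{lem:charge} by $x_e\rho_e$, sum over $e$, and apply Lemma~\ref{lem:load} to each $u\in M$. We obtain the following.

\begin{proposition}\label{prop:step}
If $M$ is locally optimal for $W$, then
\[
\sum_{e\in E}x_e\rho_eW_e^\beta\le\frac{1+\lambda}2\sum_{u\in M}g_u\rho_uW_u^\beta .
\]
\end{proposition}

We can now prove the conjecture of F\"uredi, Kahn and Seymour.

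\begin{theorem}\label{thm:fks}
For every fractional matching $x$ of a hypergraph, the vector $y=(x_e/g_e)_{e\in E}$ is a convex combination of matchings.
\end{theorem}
\begin{proof}
By packing steps, we may assume that the instance is reduced and nonempty. Let $\lambda$ be the least number, at least $1$, for which $y$ is a $\lambda$-convex combination of matchings. It exists because it is the value of a feasible, bounded linear program.

Given $w\ge0$, put $W_e:=(w_e/(g_e\rho_e))^{1/\beta}$. Let $M$ be a matching of maximum $W$-weight, with its edges of weight zero removed. Then $M$ is locally optimal, and Proposition~\ref{prop:step} says exactly that $w\cdot y\le\frac{1+\lambda}2w(M)$. By Proposition~\ref{prop:cv}, $y$ is a $\frac{1+\lambda}2$-convex combination. The minimality of $\lambda$ now forces $\lambda=1$. \qed
\end{proof}

\section{Cloning and Hypergraph $b$-Matching}\label{sec:b}

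The next lemma reduces capacitated $b$-matching to matching, as far as LP-relative guarantees are concerned.

\begin{lemma}\label{lem:clone}
Given a $b$-matching instance, we can compute in polynomial time a $b$-matching $z^0$, a hypergraph $H'=(V',E')$ with a fractional matching $x'$, and a map $\pi:E'\to E$, such that:
\begin{enumerate}
\item[(i)] $|\pi(f)|=|f|$ for every $f\in E'$;
\item[(ii)] $w\cdot z^0+\sum_{f\in E'}w_{\pi(f)}x'_f=\LP$;
\item[(iii)] for every matching $M$ of $H'$, the vector $z^0+\sum_{f\in M}\chi^{\{\pi(f)\}}$ is a $b$-matching.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x^*$ be an optimal extreme point. Put $z^0:=\lfloor x^*\rfloor$ and $x:=x^*-z^0$, and let $S$ be the support of $x$. Every $e\in S$ has $0<x^*_e<c_e$, so the columns of $A$ indexed by $S$ are linearly independent. A nonzero term in the determinant of a nonsingular $|S|\times|S|$ submatrix gives distinct vertices $o(e)\in e$, one for each $e\in S$. Such vertices can be found by bipartite matching.

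At each vertex $v$, lay out consecutive intervals $[a_{ve},a_{ve}+x_e)$, starting from $0$, for the edges $e\in S$ that contain $v$. If $v=o(e)$ for some $e$, place that edge first. Replace $v$ by the clones $(v,i)$ with $0\le i<\lceil(Ax)_v\rceil$. For $e\in S$ and $t\in[0,x_e)$, define the \emph{copy}
\[
e^t:=\{(v,\lfloor a_{ve}+t\rfloor):v\in e\}.
\]
Since $x_e<1$, each edge has at most $|e|$ distinct copies. The copies form $E'$, and $\pi$ sends each copy to its original. The value of $x'$ on a copy is the measure of the set of $t$ that produce it.

The $x'$-mass at $(v,i)$ is the length of the covered part of $[i,i+1)$, so $x'$ is a fractional matching. Properties (i) and (ii) are immediate. For (iii), note that every copy of $e$ contains $(o(e),0)$. So $M$ has at most one copy of $e$, and $z^0_e+1\le c_e$. Also, $M$ uses at most $\lceil(Ax)_v\rceil\le b_v-(Az^0)_v$ clones of $v$. \qed
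\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:fks} to $(H',x')$. A random matching $M$ drawn from the resulting convex combination satisfies
\[
\mathbb E\sum_{f\in M}g_fw_{\pi(f)}=\sum_{f\in E'}w_{\pi(f)}x'_f .
\]
Take an outcome whose value is at least this mean. Since $g_e\ge1$ for all $e$, the $b$-matching in Lemma~\ref{lem:clone}(iii) has the required weight. \qed
\end{proof}

\subsection{Polynomial-Time Algorithm}

Proposition~\ref{prop:step} needs only local optimality, and the moves to be tested are read off from the current combination. So each combination can be used to compute a better one, as in Algorithm~\ref{alg:dec}.

\begin{algorithm}
\caption{Decompose$(H,x,\eps)$ \hfill\texttt{//} write $y$ as a $(1+\eps)$-convex combination of matchings}\label{alg:dec}
\begin{algorithmic}[1]
\State Delete edges until the instance is reduced. Let $m$ be the number of edges left, and let $\delta:=\eps/4$.
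\State If $m=0$, take the empty matching with multiplier $1$, and go to line~\ref{line:pack}.
\State Set $\lambda:=m$, and write $y$ as a $\lambda$-convex combination of matchings with at most one edge each.
\For{$\lceil\log_2(2m/\eps)\rceil$ rounds}
\State Compute a $(\frac{1+\lambda}2+\delta)$-convex combination by Proposition~\ref{prop:cv}, with Lemma~\ref{lem:oracle} as the oracle.
\State Make it the current combination, and set $\lambda:=\frac{1+\lambda}2+\delta$.
\EndFor
\State Pack the deleted edges in reverse order, pad with the empty matching, and return the result.\label{line:pack}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:oracle}
Suppose we are given a reduced instance with $m\ge1$ edges, a $\lambda$-convex combination for $y$ with $\lambda\ge1$, rational weights $w\ge0$, and $\delta\in(0,1)$. In time polynomial in their size and $1/\delta$, we can find a matching $M$ with $w\cdot y\le(\frac{1+\lambda}2+\delta)\,w(M)$.
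\end{lemma}
\begin{proof}
We may assume that $w\ne0$. Put $s_e:=w_e/(g_e\rho_e)$, and scale $w$ so that $\max_es_e=1$. Let $L:=2\lceil4m/\delta\rceil^2$. By numerical approximation, compute integers $W_e\ge0$ with
\[
Ls_e^{1/\beta}-2\le W_e\le Ls_e^{1/\beta}.
\]
Then $\tilde s_e:=(W_e/L)^\beta$ satisfies $\tilde s_e\le s_e\le\tilde s_e+\delta/(4m)$, because $\frac12\le\beta\le1$.

Start from the empty matching, and perform improving insertions until $M$ is locally optimal for $W$, discarding edges of $W$-weight zero as we go. There are polynomially many insertions to test at each step. There are at most $mL$ steps, since $W$ is integral. Using $x_e\rho_e\le2$ and Proposition~\ref{prop:step}, we get
\[
w\cdot y=\sum_ex_e\rho_es_e\le\frac\delta2+\sum_ex_e\rho_e\tilde s_e\le\frac\delta2+\frac{1+\lambda}2\,w(M).
\]
Finally, Lemma~\ref{lem:charge} gives $w(M)\ge\sum_{u\in M}\tilde s_u\ge\max_e\tilde s_e\ge\frac12$. Hence $\delta/2\le\delta\,w(M)$. \qed
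\end{proof}

\begin{proof}[of Theorem~\ref{thm:alg}]
Run Algorithm~\ref{alg:dec} on the pair $(H',x')$ from Lemma~\ref{lem:clone}. After $t$ rounds we have $1\le\lambda\le1+2\delta+m2^{-t}$, so at the end $\lambda\le1+\eps$. By Proposition~\ref{prop:cv}, the size of each combination is polynomial in the size of $y$ and $\lambda$, independently of the previous combination. Each packing step adds at most one term. So the running time is polynomial.

Among the matchings in the output, choose the one that maximizes $\sum_{f\in M}g_fw_{\pi(f)}$. Its value is at least $\sum_fw_{\pi(f)}x'_f/(1+\eps)$, and Lemma~\ref{lem:clone} completes the proof. \qed
\end{proof}

\section{Application: Orders with No Projective Plane}\label{sec:plane}

We use Brooks' theorem, in the algorithmic form given by Lov\'asz~\cite{Lov}. It states that a graph of maximum degree at most $D$, where $D\ge3$, can be properly $D$-colored in polynomial time unless some component is the complete graph on $D+1$ vertices.

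\begin{proof}[of Theorem~\ref{thm:plane}]
By Lemma~\ref{lem:clone}, it suffices to treat matchings. We recurse on the number of edges. Delete the edges of nonpositive weight, compute an optimal extreme point $x$, and delete the edges with $x_e=0$. If no edge remains, return the empty matching.

Suppose that some edge $u$ has $x(N[u])\le k-1$. We then take a local ratio step, as in \cite{CL}. Obtain $w'$ by subtracting $w_u$ from the weight of every edge in $N[u]$. Solve the instance $w'$ recursively, and add $u$ to the result if it fits. The resulting matching $M$ meets $N[u]$, so
\[
w(M)\ge w'(M)+w_u\ge\frac{w'\cdot x}{k-1}+w_u\ge\frac{w\cdot x}{k-1}.
\]

Otherwise, \eqref{eq:nbhd} shows that every edge has size $k$ and $x_e<\frac1{k-1}$. So every tight vertex has degree at least $k$. Since $x$ is extreme, there are at least $|E|$ tight vertices, while there are only $k|E|$ incidences. Therefore every non-isolated vertex is tight and has degree exactly $k$. The tight constraints determine $x$, so $x_e=\frac1k$ for all $e$.

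The intersection graph of the edges now has maximum degree at most $k(k-1)$. A complete component of order $k(k-1)+1$ would be a $k$-uniform, $k$-regular hypergraph in which every two edges meet in exactly one vertex. This is a projective plane of order $k-1$, which we have excluded. So Brooks' theorem partitions $E$ into $k(k-1)$ matchings. The heaviest of them has weight at least $w(E)/(k(k-1))=w\cdot x/(k-1)$. \qed
\end{proof}

\end{document}
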